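\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ad}{Ad}
\def\R{\mathbb R}

\title[Automorphisms of free groups and bounded curvature]{Automorphism groups of free groups and bounded nonpositive curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that no finite index subgroup of $\Aut(F_n)$, $n\geq3$, or of $\Out(F_n)$, $n\geq4$, is the fundamental group of a complete manifold of bounded nonpositive curvature, of any dimension or volume. In fact, these groups do not embed in the isometry group of any Hadamard manifold of at most exponential volume growth, and all their actions on complete CAT(0) spaces have superexponential orbit growth. Parabolic isometries are allowed throughout.
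\end{abstract}
\maketitle

\section{Introduction}

Let $\Gamma$ be $\Aut(F_n)$ with $n\geq 3$ or $\Out(F_n)$ with $n\geq 4$, and let $\Gamma_0<\Gamma$ be a subgroup of finite index. The group to compare with is $\mathrm{GL}_n\mathbb Z$. It is not a CAT(0) group, but it acts properly on a symmetric space, with its unipotent elements acting as parabolics. So it is virtually the fundamental group of a complete manifold with sectional curvature $-1\leq K\leq0$. The problem we consider is whether the same is true of $\Gamma$. A related question, raised by Bridson and Vogtmann \cite[\S2.3]{BV}, is whether Outer space has a complete invariant metric of nonpositive curvature.

The earlier obstructions that we know of restrict either the isometries or the space. Gersten \cite{Ge} showed that $\Gamma$ is not a CAT(0) group, and Bridson \cite{Br1} showed that for $n\geq4$ Nielsen automorphisms have fixed points in all semisimple actions of $\Aut(F_n)$. These results do not apply when parabolics are present. The fixed point theorems of \cite{Br2,Ye} allow parabolics, but need the dimension to be bounded by a linear function of $n$. Formanek and Procesi \cite{FP} proved that $\Gamma$ is not linear, which excludes symmetric spaces. We show that the answer to the problem is no in every dimension, and that even faithful actions are impossible.

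\begin{theorem}\label{faithful}
Let $X$ be a Hadamard manifold in which the volume of balls about some point grows at most exponentially. Then no homomorphism $\Gamma_0\to\Isom(X)$ is injective.
\end{theorem}

By Bishop's volume comparison, the hypothesis holds whenever the Ricci curvature is bounded below.

\begin{corollary}\label{manifold}
The group $\Gamma_0$ is not the fundamental group of a complete Riemannian manifold with $-1\leq K\leq 0$.
\end{corollary}

The reason behind Theorem \ref{faithful} has nothing to do with smoothness, local compactness or finite dimension.

\begin{theorem}\label{growth}
For every isometric action of $\Gamma_0$ on a complete CAT(0) space $X$ and every $x\in X$,
\[
\lim_{R\to\infty}\frac1R\log\#\{\gamma\in\Gamma_0\mid d(x,\gamma x)\leq R\}=\infty .
\]
\end{theorem}

The sets being counted may be infinite. We call the action \emph{proper} if they are all finite. A space has \emph{bounded packing} if, for some $P$, every ball of radius $2$ is covered by $P$ balls of radius $1$. For example, every proper space with cocompact isometry group has bounded packing.

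\begin{corollary}\label{packing}
The group $\Gamma_0$ does not act properly on a complete CAT(0) space of bounded packing. In particular, for $n\geq4$ the topology of Outer space is not induced by a complete, $\Out(F_n)$-invariant CAT(0) metric of bounded packing.
\end{corollary}

\subsection*{What remains without a growth assumption}
If the curvature is allowed to tend to $-\infty$ arbitrarily fast, we can still say what a thin part would have to contain. Below, the dimension of a CAT(0) space is its geometric dimension in the sense of Kleiner \cite{Kl}, which for a manifold is the usual one.

\begin{theorem}\label{small}
There are $u,v\in\Gamma_0$, generating a free group of rank two, such that
\[
\inf_{x\in X}\max\{d(x,ux),d(x,vx)\}=0
\]
for every isometric action of $\Gamma_0$ on a finite dimensional complete CAT(0) space $X$.
\end{theorem}

For a torsion-free finite index subgroup of $\Out(F_n)$, the least dimension of an aspherical manifold with that fundamental group is $4n-6$ \cite{BKK}. Nonpositive curvature cannot be achieved in this dimension.

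\begin{theorem}\label{dimension}
Let $n\geq5$, and let $M$ be a complete manifold with $K\leq0$ whose fundamental group is isomorphic to a finite index subgroup of $\Out(F_n)$. Then $\dim M\geq 4n-5$.
\end{theorem}

\begin{remark}
We do not know whether $\Gamma$ acts properly on some Hadamard manifold of superexponential growth, or whether Outer space has a complete invariant CAT(0) metric without bounded packing. The group used in the proof of Theorem \ref{growth} does act properly on a CAT(0) space (see the Appendix), so a different obstruction would be needed. Our arguments say nothing about $\Out(F_3)$.
\end{remark}

\subsection*{The main tool}
Theorem \ref{growth} comes from a Pythagorean identity for drifts. The \emph{drift} of a random walk $g_m$ of isometries is the almost sure limit $\ell(g)=\lim d(x,g_mx)/m$.

\begin{theorem}\label{pythagoras}
Let $A$ and $B$ be commuting groups of isometries of a complete CAT(0) space. Let $(\alpha_i,\beta_i)$ be independent random elements of $A\times[B,B]$ with a common, finitely supported law. Put $a_m=\alpha_1\cdots\alpha_m$ and $b_m=\beta_1\cdots\beta_m$. Then the drifts of $a_m$, $b_m$ and $a_mb_m$ satisfy
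\[
\ell(ab)^2=\ell(a)^2+\ell(b)^2 .
\]
\end{theorem}

Note that $\alpha_i$ and $\beta_i$ need not be independent of each other.

\subsection*{Where the ideas come from}
Two of our steps draw on the work of Avramidi and Nguy$\tilde{\hat{\mathrm e}}$n-Phan \cite{ANP} on ends of nonpositively curved manifolds. They find horoballs that are preserved by an entire centralizer, using the Karlsson--Margulis lemma \cite[\S5]{ANP}. They then project to these horoballs, compare with obtuse Euclidean triangles, and show that each independent family of invariant horospheres uses up a dimension \cite[\S12]{ANP}. They apply this to abelian subgroups. Lemma \ref{preserved} adapts their first step to random walks, and Theorem \ref{dimension} uses the simplest case of their last. We do not need their Busemann simplices, because we can treat the horospheres one family at a time.

The relation in $\Gamma$ that we exploit is the one found by Formanek and Procesi. For a single pair of semisimple isometries, the identity in Theorem \ref{pythagoras} is classical \cite[II.6.8, II.6.12]{BH}, and arguments of that kind are used in \cite{Ge,KL,Br1}. Passing from zero drift to large growth is an elementary case of Guivarc'h's inequality \cite{Gu}. Sublinear displacement is used in a similar way for cusp groups in \cite{JW}, and zero drift is used for torsion groups in \cite{HIJKW}. Theorem \ref{small} relies on Monod's splitting theorem \cite{Mo} and on a variant of the transverse space construction of \cite{Le,CL}.

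Section \ref{obstacles} is an informal guide, and the later sections do not depend on it.

\section{Obstacles and remedies}\label{obstacles}

Let $F$ be a free group of rank two. There is a homomorphism $F\times F\to\Gamma$ and an element $t\in\Gamma$ that conjugates $(g,g)$ to $(g,1)$ for all $g\in F$. If the two factors move points in perpendicular directions, then $(g,g)$ is the hypotenuse of a right triangle with legs $(g,1)$ and $(1,g)$. Since $t$ identifies the hypotenuse with one leg, the other leg should have length zero.

\medskip\noindent\textbf{Choosing a notion of length.}
The first thing to try is translation length. The obstacle is that elements of translation length zero are no contradiction to properness: they are what one finds in a cusp. To contradict a bound on volume growth, we need exponentially many elements that are short at the same time. The remedy is to use the drift of a random walk. Like translation length it is invariant under conjugation, but its vanishing is a statement about most words of a given length.

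\medskip\noindent\textbf{Finding the right angle.}
For semisimple isometries, perpendicularity comes from the splitting of the set of minimal displacement. Here that set may be empty, and a random walk has no axis anyway. The remedy is a horoball. A walk in the first factor picks out a point at infinity, and the whole second factor fixes this point. Its commutator subgroup therefore preserves the horospheres centered there. So the first leg runs straight into a horoball and the second stays in it. Convexity of the horoball makes the angle between them at least $\pi/2$.

\medskip\noindent\textbf{Getting almost fixed points.}
For Theorem \ref{small} we measure length by the infimum of a sum of squared displacement functions. This is additive when the action of $F\times F$ splits as a product. The obstacle is that the splitting can fail if the sum has unbounded sublevel sets. But then we can move out to infinity and split off a line, without changing any of the infima. Each repetition uses up a dimension, so the process stops.

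\section{Setup and notation}

\subsection{CAT(0) spaces}\label{cat}
All CAT(0) spaces are complete and all actions are isometric. We use the following facts from \cite[II.2, II.6, II.8]{BH}. The displacement function $d_\gamma(x)=d(x,\gamma x)$ is convex. Its infimum is the translation length $|\gamma|=\lim d(x,\gamma^mx)/m$. The closest point projection to a closed convex set $C$ is $1$-Lipschitz. If $p$ is the projection of $x$ and $y\in C$, then
\begin{equation}\label{obtuse}
d(x,y)^2\geq d(x,p)^2+d(p,y)^2 .
\end{equation}
Any four points satisfy the quadrilateral inequality
\begin{equation}\label{quad}
d(x_1,x_3)^2+d(x_2,x_4)^2\leq\sum_{i\in\mathbb Z/4}d(x_i,x_{i+1})^2 .
\end{equation}
If a group fixes a point at infinity with Busemann function $h$, then $\chi(\gamma)=h(\gamma x)-h(x)$ does not depend on $x$. It defines a homomorphism to $\R$ with $|\chi(\gamma)|\leq|\gamma|$, the \emph{Busemann character}.

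\subsection{Random walks}\label{walks}
Let $g_m$ be a product of $m$ independent isometries with a common, finitely supported law, new factors being added on the right. By Kingman's theorem the drift $\ell=\ell(g)$ exists and is almost surely constant. It does not depend on the basepoint, so it is unchanged when the whole walk is conjugated by a fixed isometry. The theorem of Karlsson and Margulis \cite[Theorem 2.1]{KM} says that if $\ell>0$, then almost surely there is a unit speed geodesic ray $r$ starting at $x$ with
\[
d(g_mx,r(\ell m))=o(m).
\]
The space need not be locally compact.

\subsection{The Formanek--Procesi group}\label{fp}
Let $F=\langle x_1,x_2\rangle$ be free and let
\[
H=\langle F\times F,\ t\mid t(g,g)t^{-1}=(g,1)\text{ for all }g\in F\rangle .
\]
Formanek and Procesi \cite{FP} proved that the image of $1\times F$ in any finite dimensional linear representation of $H$ is virtually solvable. We need this only for Theorem \ref{faithful}. The next lemma is also theirs.

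\begin{lemma}\label{poison}
There is a homomorphism $H\to\Gamma$ that is injective on $1\times F$.
\end{lemma}

\begin{proof}
Let $y$ be a third basis element of $F_n$. For $g\in F$, let $\rho^y_g$ send $y$ to $yg$ and fix the other basis elements. Let $\iota_w$ be conjugation by $w\in F_n$. Since $\varphi\iota_w\varphi^{-1}=\iota_{\varphi(w)}$, the automorphisms $\rho^y_g$ and $\iota_{g'}$ commute for $g,g'\in F$, and $\rho^y_g\iota_y(\rho^y_g)^{-1}=\iota_y\iota_g$. The last equation says that $\iota_y(\rho^y_g\iota_g)\iota_y^{-1}=\rho^y_g$. So $(g,g')\mapsto\rho^y_g\iota_{g'}$ and $t\mapsto\iota_y$ define the required map to $\Aut(F_n)$. For $n\geq4$, the group $\Aut(F_{n-1})$ embeds in $\Out(F_n)$ by fixing the last basis element.
\end{proof}

We identify $1\times F$ with its image. The subgroup $\Gamma_0\cap(1\times[F,F])$ has finite index in a nonabelian free group. We fix, once and for all, two of its elements
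\[
u=(1,\bar u),\qquad v=(1,\bar v)
\]
that generate a free group of rank two.

\subsection{Finite index subgroups}\label{induce}
Suppose $\Gamma_0$ acts on $X$. Let $\widehat X$ be the space of $\Gamma_0$-equivariant maps $f\colon\Gamma\to X$, metrized as the product $X^{[\Gamma:\Gamma_0]}$. This is a CAT(0) space, finite dimensional if $X$ is, and $\Gamma$ acts on it by right translation. Evaluation at the identity is a $\Gamma_0$-equivariant, $1$-Lipschitz surjection $\widehat X\to X$. So upper bounds on displacements of elements of $\Gamma_0$ pass from $\widehat X$ to $X$. In the same way, every finite dimensional representation of $\Gamma_0$ is a quotient of the restriction of one of $\Gamma$.

\section{Horospheres preserved by a commuting group}

In this section we prove Theorem \ref{pythagoras}. Fix a basepoint $x$ and write $\ell=\ell(a)$. We have
\begin{equation}\label{leg}
d(a_mx,a_mb_m^{\pm1}x)=d(x,b_mx).
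\end{equation}
If $\ell=0$, this and the triangle inequality give $\ell(ab)=\ell(b)$, as required. So assume $\ell>0$. Fix a sample path along which all three drifts are realized and for which there is a ray $r$ from $x$ with $d(a_mx,r(\ell m))=o(m)$. Let $h$ be the Busemann function with $h(r(s))=-s$.

\begin{lemma}\label{preserved}
The function $h$ is invariant under $[B,B]$.
\end{lemma}

\begin{proof}
Let $\beta\in B$. Since $\beta$ commutes with $a_m$, we have $d_\beta(a_mx)=d_\beta(x)$. Hence
\[
d_\beta(r(\ell m))\leq d_\beta(x)+2\,d(a_mx,r(\ell m))=o(m).
\]
A convex function on $[0,\infty)$ with this property is nonincreasing. So $d_\beta$ is bounded along $r$, which means that $\beta$ fixes $r(\infty)$. The Busemann character of $B$ at $r(\infty)$ vanishes on $[B,B]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{pythagoras}]
Put $R_m=-h(a_mx)$. Since $h$ is $1$-Lipschitz, $R_m=\ell m+o(m)$, and so
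\begin{equation}\label{track}
d(r(R_m),a_mx)=o(m).
\end{equation}
For large $m$, the projection of $x$ to the horoball $\{h\leq-R_m\}$ is $r(R_m)$. By Lemma \ref{preserved}, both points $a_mb_m^{\pm1}x=b_m^{\pm1}a_mx$ lie in this horoball. Now \eqref{obtuse}, \eqref{leg} and \eqref{track} give
\begin{equation}\label{lower}
\begin{split}
d(x,a_mb_m^{\pm1}x)^2&\geq R_m^2+d(r(R_m),a_mb_m^{\pm1}x)^2\\
&=\bigl(\ell(a)^2+\ell(b)^2\bigr)m^2+o(m^2).
\end{split}
\end{equation}
On the other hand, \eqref{quad} applied to $x$, $a_mx$, $a_mb_mx$, $b_mx$ gives
\[
d(x,a_mb_mx)^2+d(x,a_mb_m^{-1}x)^2\leq2\bigl(\ell(a)^2+\ell(b)^2\bigr)m^2+o(m^2).
\]
So both inequalities in \eqref{lower} are equalities up to $o(m^2)$.
\end{proof}

\section{Too many short words}

\begin{proposition}\label{count}
Let $\Gamma_0$ act on a CAT(0) space $X$, let $x\in X$ and let $\epsilon>0$. For all large $m$, at least half of the $2^m$ positive words of length $m$ in $u$ and $v$ move $x$ by at most $\epsilon m$.
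\end{proposition}

\begin{proof}
By \ref{induce} we may assume that all of $\Gamma$, and hence $H$, acts on $X$. Choose $s_1,s_2,\dots$ independently and uniformly from $\{\bar u,\bar v\}\subset[F,F]$, and put $w_m=s_1\cdots s_m$. Apply Theorem \ref{pythagoras} with $A$ and $B$ the images of $F\times1$ and $1\times F$, and with
\[
a_m=(w_m,1),\qquad b_m=(1,w_m).
\]
Since $t\,a_mb_m\,t^{-1}=a_m$ for all $m$, we have $\ell(ab)=\ell(a)$. Therefore $\ell(b)=0$. So $d(x,b_mx)/m$ tends to zero almost surely, and hence in probability. It remains to note that $b_m$ is uniformly distributed on the positive words of length $m$.
\end{proof}

The words in Proposition \ref{count} are distinct elements of $\Gamma_0$. To use this when the action is not discrete, we need an upper bound that counts components of the isometry group.

\begin{lemma}\label{components}
Let $X$ be a Hadamard manifold, $x\in X$ and $G=\Isom(X)$. There is a constant $C$ such that, for all $R$, the set $\{g\in G\mid d(x,gx)\leq R\}$ meets at most $C\vol B(x,R+1)$ components of $G$.
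\end{lemma}

\begin{proof}
The group $G$ is a Lie group, and $\{g\mid d(x,gx)\leq2\}$ is compact. So this set meets a finite number $N$ of components. Let $g_1,\dots,g_k$ lie in distinct components and move $x$ by at most $R$. If $B(g_ix,1)$ meets $B(g_jx,1)$, then $g_j^{-1}g_i$ moves $x$ by at most $2$. For fixed $j$ the elements $g_j^{-1}g_i$ lie in distinct components, so this happens for at most $N$ values of $i$. Hence $k\vol B(x,1)\leq N\vol B(x,R+1)$.
\end{proof}

\section{Finishing the proofs of Theorems \ref{faithful} and \ref{growth}}

\begin{proof}[Proof of Theorem \ref{growth}]
Apply Proposition \ref{count} with $m=\lfloor R/\epsilon\rfloor$. It shows that the lower limit in question is at least $(\log2)/\epsilon$, and $\epsilon$ is arbitrary.
\end{proof}

\begin{proof}[Proof of Corollary \ref{packing}]
In a geodesic space with packing constant $P$, a ball of integer radius $R\geq1$ is covered by $P^{R-1}$ unit balls, by induction on $R$. If the action is proper, then the number of $\gamma$ with $\gamma x$ in a given unit ball is at most the finite number $\#\{\gamma\mid d(x,\gamma x)\leq2\}$. So orbits grow at most exponentially, contradicting Theorem \ref{growth}.

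Outer space is locally compact, so for a complete geodesic metric its closed balls would be compact. Since $\Out(F_n)$ acts properly discontinuously \cite{CV}, the action would be proper.
\end{proof}

\begin{proof}[Proof of Theorem \ref{faithful}]
Suppose $\Gamma_0$ is a subgroup of $G=\Isom(X)$. Let $G^\circ$ be the identity component and put $D=\langle u,v\rangle\cap G^\circ$.

If $D$ is trivial, then distinct words in $u$ and $v$ lie in distinct components of $G$. Proposition \ref{count} and Lemma \ref{components} then give
\[
2^{m-1}\leq C\vol B(x,\epsilon m+1)
\]
for every $\epsilon>0$ and all large $m$. For small $\epsilon$ this contradicts the bound on volume growth.

So $D$ is a nontrivial normal subgroup of $\langle u,v\rangle$, and hence a nonabelian free group. The kernel of the adjoint representation of $G^\circ$ is central, and $D$ has trivial center, so $\Ad$ is injective on $D$. But $\Ad$ is a finite dimensional representation of $\Gamma_0$. By \ref{induce} and the theorem of Formanek and Procesi quoted in \ref{fp}, the group $\Ad(D)$ is virtually solvable. This is a contradiction.
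\end{proof}

\section{Spending one dimension at a time}

Here we prove Theorem \ref{small}. If a group $\Lambda$ acts on a CAT(0) space $Y$ and $\Sigma$ is a finite list of elements of $\Lambda$, put
\[
e_Y(\Sigma)=\inf_{y\in Y}\sum_{\gamma\in\Sigma}d_\gamma(y)^2 .
\]
This number is additive over products with diagonal actions. It does not change when $Y$ is replaced by a nonempty closed convex invariant subset, because the projection to that subset is equivariant and $1$-Lipschitz.

Following \cite{Mo}, call the action \emph{evanescent} if there is an unbounded subset of $Y$ on which each $d_\gamma$ is bounded. Monod's splitting theorem \cite[Theorem 9]{Mo} says that a non-evanescent action of a product $\Lambda_1\times\Lambda_2$ has a nonempty closed convex invariant subset which splits equivariantly as $Y_1\times Y_2$, with $\Lambda_i$ acting only on $Y_i$. The next lemma deals with the other case.

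\begin{lemma}\label{line}
Suppose the action of $\Lambda$ on $Y$ is evanescent. Then $\Lambda$ acts on a pointed ultralimit of $Y$, preserving a closed convex subset $\R\times Y'$. The action on this subset is diagonal, it is by translations on $\R$, and $e_{\R\times Y'}(\Sigma)=e_Y(\Sigma)$ for every $\Sigma$.
\end{lemma}

\begin{proof}
Fix $o\in Y$. Choose points $y_i$ and constants $C_\gamma$ with $1\leq L_i=d(o,y_i)\to\infty$ and $d_\gamma(y_i)\leq C_\gamma$. For $y\in Y$, let $p_i(y)$ be the point a fraction $L_i^{-1/2}$ of the way from $y$ to $y_i$. By convexity,
\begin{equation}\label{push}
d(p_i(y),p_i(o))\leq d(y,o),\qquad d_\gamma(p_i(y))\leq d_\gamma(y)+C_\gamma L_i^{-1/2}.
\end{equation}
So $\Lambda$ acts on the ultralimit $Z$ of the pointed spaces $(Y,p_i(o))$. Displacements in $Z$ are limits of displacements in $Y$, so $e_Z\geq e_Y$. By \eqref{push}, each $y\in Y$ gives a point $(p_i(y))$ of $Z$ that every $\gamma$ moves by at most $d_\gamma(y)$. Hence $e_Z=e_Y$.

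The distances from $p_i(o)$ to $o$ and to $y_i$ both tend to infinity. So the segments $[o,y_i]$ converge to a geodesic line $c$ in $Z$, along which $d_\gamma\leq\max\{d_\gamma(o),C_\gamma\}$. Thus $\Lambda$ fixes both endpoints of $c$. The union of the lines parallel to $c$ is a closed convex invariant subset, and it splits as $\R\times Y'$ \cite[II.2.14]{BH}. Since $\Lambda$ permutes these oriented lines, its action has the stated form.
\end{proof}

\begin{proposition}\label{almost}
Let $H$ act on a finite dimensional CAT(0) space $X$. Then $e_X(1\times S)=0$ for every finite list $S$ in $[F,F]$.
\end{proposition}

\begin{proof}
Let $\Lambda=F\times F$ and $Y_0=X$. As long as the action of $\Lambda$ on $Y_k$ is evanescent, let $Y_{k+1}=Y_k'$ be given by Lemma \ref{line}. By induction $X_k=\R^k\times Y_k$ satisfies $e_{X_k}=e_X$ on lists in $\Lambda$, and $X_{k+1}$ is a convex subset of an ultralimit of $X_k$. Ultralimits do not raise dimension \cite[Lemma 11.1]{Ly}. So $k\leq\dim X_k\leq\dim X$, and for some $k$ the action on $Y_k$ is not evanescent. Let $Z_1\times Z_2\subset Y_k$ be given by Monod's theorem.

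Write $\Delta S$ for the list of the elements $(s,s)$, $s\in S$. Commutators act trivially on $\R^k$. Therefore
\begin{gather*}
e_X(S\times1)=e_{Z_1}(S),\qquad e_X(1\times S)=e_{Z_2}(S),\\
e_X(\Delta S)=e_{Z_1}(S)+e_{Z_2}(S).
\end{gather*}
The isometry $t$ of $X$ conjugates $\Delta S$ to $S\times1$, so $e_X(\Delta S)=e_X(S\times1)$. It follows that $e_X(1\times S)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{small}]
Apply Proposition \ref{almost} to the space $\widehat X$ of \ref{induce}, with $S=(\bar u,\bar v)$, and project to $X$.
\end{proof}

\section{A horosphere needs room}

This section proves Theorem \ref{dimension}. So $n\geq5$, $\Gamma=\Out(F_n)$, and $\Gamma_0$ acts by covering transformations on $X=\widetilde M$. The plan is to show that a subgroup which already needs $4n-6$ dimensions preserves a horosphere.

\subsection{The subgroup}
Let $F=\langle x_1,x_2\rangle<F_n$. For each of the other $n-2$ basis elements $y$ and each $g\in F$, we have the automorphisms $\rho^y_g\colon y\mapsto yg$ and $\lambda^y_g\colon y\mapsto g^{-1}y$, fixing the rest of the basis. Together they form a copy of $F^k$ with $k=2n-4$. Let $Q<\Aut(F)$ be a free group of rank two that injects into $\Out(F)$, and let it fix the other basis elements. The group $W=F^k\rtimes Q$ contains no nontrivial inner automorphism, so it embeds in $\Gamma$.

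We use the following result of Bestvina, Kapovich and Kleiner \cite[Theorem 1 and Corollary 27]{BKK}. If $F_0$ and $Q_0$ are finitely generated nonabelian free groups, then a semidirect product $F_0^k\rtimes Q_0$ does not act properly discontinuously on a contractible manifold of dimension less than $2k+2$.

Let $y,z,z'$ be distinct basis elements outside $F$. Let $\tau$ send $z\mapsto zy$, and let $\tau'$ send $z\mapsto zy$ and $z'\mapsto z'y$. Evaluating on the basis gives
\begin{equation}\label{conj}
\tau^{-1}\rho^y_g\,\tau=\rho^y_g\rho^z_g,\qquad \tau'^{-1}\rho^y_g\,\tau'=\rho^y_g\rho^z_g\rho^{z'}_g .
\end{equation}

\begin{lemma}\label{neutral}
In any action of $\Gamma$ on a CAT(0) space, all $\rho^y_g$ and $\lambda^y_g$ have translation length zero.
\end{lemma}

\begin{proof}
Let $\alpha$ and $\beta$ be commuting isometries. Applying \eqref{quad} to $x$, $\alpha^mx$, $\alpha^m\beta^mx$, $\beta^mx$ and letting $m\to\infty$ gives
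\[
|\alpha\beta|^2+|\alpha\beta^{-1}|^2\leq2|\alpha|^2+2|\beta|^2 .
\]
The same inequality for the pair $\alpha\beta,\alpha\beta^{-1}$ is the reverse inequality. So on an abelian group $|\cdot|^2$ satisfies the parallelogram law, and is a quadratic form. In particular, for commuting $\alpha,\beta,\gamma$,
\[
|\alpha\beta\gamma|^2=|\alpha\beta|^2+|\beta\gamma|^2+|\alpha\gamma|^2-|\alpha|^2-|\beta|^2-|\gamma|^2 .
\]
Take $\alpha,\beta,\gamma$ to be $\rho^y_g,\rho^z_g,\rho^{z'}_g$. By \eqref{conj} and permutations of the basis, all seven elements in this formula are conjugate. So the right side is zero and $|\rho^y_g|=0$. Finally, inverting $y$ conjugates $\rho^y_g$ to $\lambda^y_g$.
\end{proof}

\subsection{Proof of Theorem \ref{dimension}}
Put $W_0=W\cap\Gamma_0$ and
\[
N=\{\rho^z_g\mid g\in[F,F]\}\cap\Gamma_0 .
\]
Then $N$ is a nontrivial normal subgroup of $W_0$. By \eqref{conj}, the assignments $(g,g')\mapsto\rho^y_g\rho^z_{g'}$ and $t\mapsto\tau$ define a homomorphism $H\to\Gamma$. So, by Proposition \ref{almost} and \ref{induce}, the closed convex sets
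\[
\{x\in X\mid d_\gamma(x)\leq\epsilon\text{ for all }\gamma\in S\},\qquad S\subset N\text{ finite},\ \epsilon>0,
\]
are nonempty. They form a filtering family that is permuted by $W_0$. Their intersection is empty because $N$ acts freely. By \cite[Theorem 1.1]{CL}, the intersection of the boundaries at infinity of such a family is nonempty and has intrinsic radius at most $\pi/2$ in the Tits metric. It is a finite dimensional CAT(1) space, and such a space of radius at most $\pi/2$ has a point fixed by all its isometries \cite[Proposition 1.4]{BL}. Thus $W_0$ fixes a point $\xi$ at infinity. Let $\chi\colon W_0\to\R$ be its Busemann character.

Choose a characteristic finite index subgroup $F_0<F$ with $F_0^k<\Gamma_0$. Choose also a free subgroup $Q_0$ of rank two in the commutator subgroup of $Q\cap\Gamma_0$. Then $\chi$ vanishes on $Q_0$. By Lemma \ref{neutral} and \ref{induce}, it vanishes on each factor of $F_0^k$ as well. So $F_0^k\rtimes Q_0$ acts properly discontinuously on a horosphere centered at $\xi$. This is a contractible manifold of dimension $\dim M-1$. Hence
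\[
\dim M-1\geq 2k+2=4n-6 .
\]
This proves Theorem \ref{dimension}. \qed

\section*{Appendix: A proper action of $H$}

We show that the packing hypothesis in Corollary \ref{packing} cannot be removed by looking at $H$ alone.

\begin{proposition}
The group $H$ acts properly on a locally compact, three dimensional CAT(0) space.
\end{proposition}

\begin{proof}
Let $T$ be the Cayley tree of $F$, with base vertex $o$. The warped product $V=\R\times_{e^s}(T\times T)$ is CAT(0) \cite{AB}, and $F\times F$ acts on it properly. If $C\subset T\times T$ is closed and convex, then $\R\times_{e^s}C$ is convex in $V$, since the projection to $C$ gives a $1$-Lipschitz retraction onto it. Let $E=\R\times_{e^s}T$. The maps
\[
(s,p)\mapsto(s,p,o),\qquad(s,p)\mapsto(s-\log\sqrt2,\,p,\,p)
\]
are isometric embeddings $E\to V$. They are equivariant with respect to $g\mapsto(g,1)$ and $g\mapsto(g,g)$, respectively. Use them to glue copies of $E\times[0,1]$ to copies of $V$, in the pattern of the Bass--Serre tree of $H$. The result is a three dimensional CAT(0) space with a properly discontinuous action of $H$ \cite[II.11.21]{BH}. The translates of $T\times\{o\}$ and of the diagonal form a locally finite family in $T\times T$. So the space is locally compact, its closed balls are compact, and the action is proper.
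\end{proof}

\begin{remark}
Parabolics cannot be avoided here. For a walk with a single step $(g,g)$, $g\in[F,F]$, Theorem \ref{pythagoras} reads $|(g,g)|^2=|(g,1)|^2+|(1,g)|^2$. So $|(1,g)|=0$, and $H$ has no proper semisimple action. This special case also follows directly from the splitting of the set of minimal displacement of $(1,g)$. It is incompatible with the proper action of $H$ on a finite dimensional CAT(0) cube complex stated in \cite[Theorem 1]{Ga}, since automorphisms of such a complex are semisimple.
\end{remark}

\end{document}
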